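\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\TB}{\overline{tb}}
\newcommand{\br}{\operatorname{br}}

\begin{document}

\title{On the arc index and crossing number of a satellite link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a satellite link with wrapping number $\omega$ and companion $K$ has arc index at least $\omega(\alpha(K)-2)$, for every $K$ outside a class of algebraically slice knots. We deduce that a proper satellite of an alternating knot has more crossings than its companion, whatever the pattern. This settles Problem 1.67 of Kirby's list for alternating companions.
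\end{abstract}

\maketitle

\section{Introduction}

A \textit{pattern} is an oriented link $P$ in the solid torus $S^1\times D^2$. Its \textit{wrapping number} $\omega(P)$ is the least number of points in which it meets a meridian disk, and its \textit{winding number} $w(P)$ is the algebraic count of those points. Tying the solid torus into a nontrivial knot $K$, with the Seifert framing, turns $P$ into the \textit{satellite} $P(K)$ with \textit{companion} $K$. We always assume that $\omega(P)\geq 1$, and we call the satellite \textit{proper} if $P$ is not isotopic to the core.

Schubert \cite{Schubert} proved that the bridge number of $P(K)$ is at least $\omega(P)$ times that of $K$. Much less is known about the crossing number. Problem 1.67 of Kirby's list \cite{Kirby} asks whether a proper satellite knot always satisfies $c(P(K))>c(K)$. Lackenby \cite{Lackenby} showed that $c(P(K))\geq 10^{-13}c(K)$. Freedman and He \cite{FH} proved that $c(P(K))\geq w(P)^2(2g(K)-1)$, where $g(K)$ is the genus, but this says nothing when the winding number is zero. For adequate companions, the Jones polynomial gives strong bounds when the pattern is special: it has been applied to Whitehead doubles \cite{KL}, to cables \cite{KM}, and to patterns that are themselves adequate \cite{Pascual}.

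We answer the question for alternating companions and arbitrary patterns, including all patterns of winding number zero.

\begin{theorem}\label{thm:crossing}
Let $K$ be a nontrivial alternating knot, and let $S$ be a satellite knot with companion $K$ and wrapping number $\omega$. Then
\[c(S)\geq \omega\, c(K)-2,\]
and $c(S)\geq\omega\,c(K)$ if $S$ is prime. If $S$ is a proper satellite, then $c(S)>c(K)$.
\end{theorem}

The proof goes through the \textit{arc index} $\alpha(L)$, the least number of vertical segments in a grid diagram of the link $L$. Dynnikov and Prasolov \cite{DP} proved that $\alpha(L)=-\TB(L)-\TB(L^*)$, where $\TB$ is the maximum Thurston-Bennequin number and $L^*$ is the mirror of $L$. Del Valle V\'ilchez and Lowrance \cite{dVL} used this formula to compute the arc index of an adequate link, by treating the link and its mirror as two separate Legendrian problems. We apply the same idea to satellites and obtain an analogue of Schubert's inequality.

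Call a knot $K$ \textit{exceptional} if it is algebraically slice and at least one of $\TB(K)$ and $\TB(K^*)$ is greater than $-2$. No nontrivial alternating knot is exceptional (Lemma~\ref{lem:alt}).

\begin{theorem}\label{thm:arc}
Let $K$ be a knot that is not exceptional, and let $S$ be a satellite link with companion $K$ and wrapping number $\omega$. Then
\[\alpha(S)\geq \omega\,(\alpha(K)-2).\]
\end{theorem}

The factor $\omega$ is optimal, since some satellites have $\alpha(S)\leq\omega\,\alpha(K)$. The arc index of a companion first appeared in the work of Birman and Menasco \cite{BM} on the braid index of satellites, and Lee and Takioka \cite{LT} studied the arc index of cables and Whitehead doubles. One difficulty in proving a general lower bound is that a grid diagram that cannot be simplified need not display the companion torus \cite{Kazantsev}.

We do not look for the torus in a grid diagram. Instead, we take Legendrian representatives of $S$ and $S^*$ with maximum Thurston-Bennequin number and remove from $S^3$ the two contact solid tori that contain them. We tie one of these into a torus knot and the other into its mirror. The two results are again mirror images, so the formula of Dynnikov and Prasolov bounds their arc index from above. The torus knot is chosen so that its bridge number is almost half its arc index, and then Schubert's inequality gives the lower bound we need.

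Section~\ref{sec:pre} collects the results we use on arc index, satellites, and convex tori. In Section~\ref{sec:tori}, we show that the contact solid tori above can be tied into other knots. We prove Theorem~\ref{thm:arc} in Section~\ref{sec:arc}. In Section~\ref{sec:alt}, we prove Theorem~\ref{thm:crossing} and a version of it for adequate companions.

\section{Preliminaries}\label{sec:pre}

In this section, we fix notation and state the results that we quote. All links are oriented, and $S^3$ carries its standard contact structure.

\subsection{Arc index}
A grid diagram $D$ of $L$ with $m$ vertical segments determines Legendrian fronts $F_D$ and $F_{D^*}$ of the link types $L$ and $L^*$. Their writhes are opposite and together they have $m$ right cusps, so
\begin{equation}\label{eq:grid}
tb(F_D)+tb(F_{D^*})=-m.
\end{equation}
Dynnikov and Prasolov showed that both fronts maximize $tb$ when $D$ is minimal.

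\begin{theorem}[{\cite[Cor.~3]{DP}}]\label{thm:DP}
Every link $L$ satisfies $\alpha(L)=-\TB(L)-\TB(L^*)$.
\end{theorem}

The top end of each vertical segment of $D$ is a local maximum of exactly one of the functions $y+x$ and $y-x$. Hence one of these functions has at most $m/2$ local maxima on the link, and the bridge number satisfies
\begin{equation}\label{eq:bridge}
2\br(L)\leq\alpha(L).
\end{equation}

Bae and Park \cite{BP} proved that $\alpha(L)\leq c(L)+2$ for every non-split link. Jin and Park \cite{JP} improved this to $\alpha(L)\leq c(L)$ when $L$ is also prime and non-alternating. Cromwell \cite{Cromwell} proved that $\alpha(K_1\#K_2)=\alpha(K_1)+\alpha(K_2)-2$. A nontrivial knot has arc index at least five.

For a diagram $D$, let $c_\pm(D)$ be the numbers of positive and negative crossings, and let $|s_AD|$ and $|s_BD|$ be the numbers of circles in the all-$A$ and all-$B$ Kauffman states. The first statement below is due to K\'alm\'an, and the second to del Valle V\'ilchez and Lowrance.

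\begin{theorem}[{\cite[Cor.~6]{Kalman}, \cite{dVL}}]\label{thm:adequate}
Let $D$ be an adequate diagram of a knot $K$. Then
\[\TB(K)=c_+(D)-c_-(D)-|s_AD|\]
and
\[\alpha(K)=|s_AD|+|s_BD|=c(K)+2-2g_T(K),\]
where $g_T(K)$ is the Turaev genus. In particular, $\alpha(K)=c(K)+2$ if $K$ is alternating.
\end{theorem}

\subsection{Satellites}
We use Schubert's inequality in the following form.

\begin{theorem}[\cite{Schubert,Schultens}]\label{thm:Schubert}
If $J$ is a nontrivial knot and $P$ is a pattern, then $\br(P(J))\geq\omega(P)\br(J)$.
\end{theorem}

The theorem is usually stated for patterns with one component. The proof in \cite{Schultens} does not use this assumption; see also \cite{TT}, where links are allowed. Schubert also proved that the torus knot $T_{p,p+1}$ has bridge number $p$.

Let $\tau$ be the diffeomorphism of $S^1\times D^2$ that inserts a right-handed full twist along a meridian disk. Let $P^*$ be the image of $P$ under a reflection of the $D^2$ factor. Neither operation changes the wrapping number or the winding number, and
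\[(\tau^kP)^*=\tau^{-k}P^*,\qquad P(K)^*=P^*(K^*).\]
Here and below, patterns are considered up to smooth isotopy.

Let $V\subset S^3$ be a solid torus with core $K$, Seifert longitude $\lambda$, and meridian $\mu$. The curve $p\lambda+q\mu$ has \textit{slope} $q/p$. A solid torus inside $V$ is \textit{concentric} if its boundary is parallel to $\partial V$.

Let $J^1(S^1)=S^1\times\mathbb R^2$ carry the contact structure $\ker(dz-y\,d\theta)$, and identify it with the interior of $S^1\times D^2$. For a Legendrian link $\Lambda\subset J^1(S^1)$, define $tb(\Lambda)$ to be the writhe of its front minus the number of right cusps. A contact embedding $\varphi\colon V\to J^1(S^1)$ is \textit{$t$-framed} if its image is concentric and it takes the oriented longitude of slope $t$ to $S^1\times\{\mathrm{pt}\}$. The orientation condition can always be arranged by composing with $(\theta,y,z)\mapsto(-\theta,y,-z)$.

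Suppose that $\varphi$ is $t$-framed, that $\mathcal L\subset V$ is a Legendrian link, and that $\Lambda=\varphi(\mathcal L)$ has winding number $w$. Then
\begin{equation}\label{eq:sat}
\mathcal L\text{ has link type }(\tau^t\Lambda)(K)\qquad\text{and}\qquad tb(\mathcal L)=w^2t+tb(\Lambda).
\end{equation}
The second formula holds because a full twist increases the linking number of $\Lambda$ with its contact push-off by $w^2$.

Conversely, any Legendrian link $\Lambda\subset J^1(S^1)$ can be scaled into a standard neighborhood of any Legendrian knot $\gamma$. The result is the \textit{Legendrian satellite} $\Lambda(\gamma)$ \cite{NT,EV}, and it satisfies \eqref{eq:sat} with $t=tb(\gamma)$.

\subsection{Convex tori}
Any torus can be made convex by a small perturbation. The \textit{slope} of a convex torus is the slope of its dividing curves, and the boundary of a tight solid torus never has slope $\infty$. Two slopes are \textit{adjacent} if they are represented by curves that meet once. A tight thickened torus with convex boundary is \textit{non-rotative} if all of its boundary-parallel convex tori have the same slope.

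We need the following parts of the classification of Giroux \cite{Giroux} and Honda \cite{Honda}. As usual, contact structures are compared up to the addition of an invariant collar to the boundary.

\begin{theorem}[{\cite[Sec.~2, 4, and 5]{Honda}}]\label{thm:Honda}
Let $V$ be a tight solid torus whose boundary is convex of slope $r$.
\begin{enumerate}[label=(\roman*), leftmargin=*]
\item The solid torus $V$ is the union of a concentric solid torus with two dividing curves of slope $r$ and a non-rotative layer.
\item A non-rotative layer is determined by the dividing set of a convex horizontal annulus. The dividing sets that occur are the systems of arcs in which at least two arcs join the two boundary circles, and each is realized by an $S^1$-invariant contact structure. If there are only two arcs, then the layer is an invariant collar.
\item If $\partial V$ has two dividing curves and $r$ is an integer, then $V$ is a standard neighborhood of a Legendrian knot whose contact framing has slope $r$.
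\item Suppose that $\partial V$ has two dividing curves and that $n<r<n+1$ for an integer $n$. Let $n=r_0<r_1<\dots<r_k=r$ be the shortest increasing sequence in which consecutive slopes are adjacent. Then $V$ is the union of a standard neighborhood of slope $n$ and $k$ basic slices, the $i$th having boundary slopes $r_{i-1}$ and $r_i$. Each slice has a sign, and the signs determine the contact structure. If all signs agree, then $V$ embeds concentrically in a standard neighborhood of slope $n+1$. If two consecutive signs differ, then the union of those two slices is virtually overtwisted.
\end{enumerate}
\end{theorem}

A convex torus is \textit{mixed} if it lies between two basic slices whose union is virtually overtwisted. Christian and Menke proved that a symplectic filling splits along a mixed torus. We need only the smooth content of their theorem.

\begin{theorem}[{\cite[Th.~1.1]{CM}}]\label{thm:CM}
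Let $W$ be an exact symplectic filling of a closed contact $3$-manifold $M$, and let $T\subset M$ be a mixed torus of slope $r$. Then there is a slope $s$ adjacent to $r$ such that $W$ is obtained by attaching a round $1$-handle $S^1\times D^1\times D^2$ to a possibly disconnected filling $W'$. The boundary of $W'$ is obtained by cutting $M$ along $T$ and Dehn filling both of the resulting tori along $s$.
\end{theorem}

\section{Solid tori in the standard contact sphere}\label{sec:tori}

In this section, we show that a solid torus in $S^3$ whose core is not exceptional embeds in $J^1(S^1)$ with a controlled framing. Some hypothesis on the core is needed. McCullough \cite{McCullough}, building on examples of Yasui \cite{Yasui}, found knotted solid tori in $S^3$ that are virtually overtwisted, and these do not embed concentrically in $J^1(S^1)$. The next lemma restricts where this can happen. Its proof is close in spirit to the work of Lidman and Sivek \cite{LS} on reducible Legendrian surgeries.

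\begin{lemma}\label{lem:mixed}
Let $V\subset S^3$ be a solid torus with core $K$. If $\partial V$ is a mixed torus whose slope $r$ is not an integer, then $|r|\leq 1/2$ and $K$ is algebraically slice.
\end{lemma}
\begin{proof}
Apply Theorem~\ref{thm:CM} to the filling $W=B^4$. The slope $s$ is adjacent to the non-integer $r$, so $s\neq\infty$. Therefore $\partial W'$ is the disjoint union of the surgered manifold $S^3_s(K)$ and a lens space with finite, possibly trivial, fundamental group. Attaching a round handle does not change the Euler characteristic, so $\chi(W')=1$. Moreover, $W'$ embeds in $B^4$ and hence in $S^4$.

Suppose that $s\neq0$. Then both components of $\partial W'$ are rational homology spheres. The Mayer-Vietoris sequence of $W'$ and its complement in $S^4$ gives
\[H_1(W';\mathbb Q)=H_2(W';\mathbb Q)=0.\]
If $W'$ has $j$ components, then $H_3(W';\mathbb Q)\cong H^1(W',\partial W';\mathbb Q)$ has rank $2-j$. Thus $\chi(W')=j-(2-j)$ is even, which is a contradiction.

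Hence $s=0$. The non-integer slopes adjacent to $0$ are $\pm1/n$ with $n\geq2$, so $|r|\leq 1/2$. Also $S^3_0(K)$ embeds in $S^4$, where it bounds two regions $X$ and $X'$. Since
\[\mathbb Z\cong H_1(S^3_0(K))\cong H_1(X)\oplus H_1(X'),\]
we may assume that $H_1(X')=0$ and that $H_1(X)\cong\mathbb Z$ is generated by a meridian of $K$. By Alexander duality, $X$ has the homology of a circle. Attach a $2$-handle to $X$ along the meridian so as to undo the surgery. The result is a homology ball with boundary $S^3$, in which $K$ bounds the cocore of the handle. A knot that is slice in a homology ball is algebraically slice.
\end{proof}

\begin{proposition}\label{prop:embed}
Let $K$ be a knot that is not exceptional, and let $V\subset S^3$ be a solid torus with core $K$ and convex boundary. Then $V$ has a $t$-framed contact embedding in $J^1(S^1)$ for some integer $t\leq\TB(K)+1$.
\end{proposition}
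\begin{proof}
Let $r$ be the slope of $\partial V$. We first reduce to the case of two dividing curves. Write $V$ as the union of a solid torus $V_0$ and a non-rotative layer, as in Theorem~\ref{thm:Honda}(i). On a horizontal annulus $A$ of the layer, two dividing arcs join the two boundary circles, and all other arcs have both endpoints on the outer circle.

If there are such other arcs, then one of them has consecutive endpoints $x$ and $x'$. Let $x''$ be the next endpoint after $x'$. Enlarge $A$ by an outer collar in which $x'$ is joined to $x''$ and every other endpoint runs straight across. Since $x'$ and $x''$ lie on different arcs of $A$, this creates no closed curve, and it lowers the number of arcs by one. After finitely many steps only two arcs remain. By Theorem~\ref{thm:Honda}(ii), the original layer is contained in an invariant collar of $\partial V_0$. Hence $V$ embeds concentrically in a copy of $V_0$, preserving slopes, and it suffices to embed $V_0$.

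If $r$ is an integer, then $V_0$ is a standard neighborhood of a Legendrian representative of $K$ with Thurston-Bennequin number $r$, and we take $t=r\leq\TB(K)$.

Otherwise, decompose $V_0$ as in Theorem~\ref{thm:Honda}(iv). It contains a standard neighborhood of slope $n$, so $n\leq\TB(K)$. Suppose that two consecutive slices have different signs. Their common boundary is a mixed torus of slope $r_i$, where $n<r_i<n+1$, and it bounds a solid torus with core $K$. Lemma~\ref{lem:mixed} shows that $K$ is algebraically slice and that $n\geq-1$. Then $\TB(K)\geq-1$, so $K$ is exceptional, contrary to our assumption.

Therefore all signs agree, and $V_0$ embeds concentrically in a standard neighborhood of slope $n+1$. We take $t=n+1$.
\end{proof}

The standard neighborhood in the last step is abstract. We do not claim that $V$ can be thickened inside $S^3$.

\section{Arc index of satellite links}\label{sec:arc}

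In this section, we prove an inequality for Legendrian patterns and combine it with Proposition~\ref{prop:embed} to prove Theorem~\ref{thm:arc}.

\subsection{Cyclic covers of patterns}
For $N\geq1$, let $P^{(N)}$ be the preimage of the pattern $P$ under the $N$-fold cyclic cover of the solid torus. It has the same winding number as $P$, and
\[(\tau^kP)^{(N)}=\tau^{Nk}P^{(N)},\qquad (P^*)^{(N)}=(P^{(N)})^*.\]
If $\Lambda$ is Legendrian, then the front of $\Lambda^{(N)}$ consists of $N$ copies of the front of $\Lambda$, so $tb(\Lambda^{(N)})=N\,tb(\Lambda)$. The following lemma is a standard exchange argument, which we include for completeness.

\begin{lemma}\label{lem:cover}
The patterns $P$ and $P^{(N)}$ have the same wrapping number.
\end{lemma}
\begin{proof}
Write $|F|$ for the number of points in which a surface $F$ meets $P$ or $P^{(N)}$. Let $D$ be a meridian disk with $|D|=\omega(P)$, and let $\widetilde D$ be the union of its $N$ lifts. Each lift shows that $\omega(P^{(N)})\leq\omega(P)$.

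Conversely, let $E$ be any meridian disk in the cover. Isotope $\partial E$ off $\partial\widetilde D$ and put $E$ in general position, so that $E\cap\widetilde D$ consists of circles that miss the link. Each such circle $\delta$ bounds a disk $E_\delta\subset E$ and a disk $D_\delta\subset\widetilde D$.

If $E_\delta$ is innermost on $E$, then it projects to an embedded disk whose interior misses $D$. Substituting this disk for the projection of $D_\delta$ turns $D$ into another meridian disk. The minimality of $|D|$ gives $|D_\delta|\leq|E_\delta|$.

Now consider the least of all the numbers $|E_\delta|$ and $|D_\delta|$. Passing to a subdisk does not increase the count, so this least value is attained by an innermost disk. By the previous paragraph it is attained by some $D_\delta$, and hence by some $D_\delta$ that is innermost on $\widetilde D$. For this circle, replace $E_\delta$ by a push-off of $D_\delta$. The new disk is embedded, meets the link no more often than $E$, and meets $\widetilde D$ in fewer circles.

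By induction we may assume that $E$ is disjoint from $\widetilde D$. Then $E$ projects to an embedded meridian disk, and $|E|\geq\omega(P)$.
\end{proof}

\subsection{An inequality for Legendrian patterns}

\begin{proposition}\label{prop:pattern}
Let $\Lambda_+$ and $\Lambda_-$ be Legendrian links in $J^1(S^1)$ with winding number $w$ and wrapping number $\omega$. Suppose that $\Lambda_-^*=\tau^{-a}\Lambda_+$ as smooth patterns, for some integer $a\geq1$. Then
\[w^2a-tb(\Lambda_+)-tb(\Lambda_-)\geq\omega a.\]
\end{proposition}
\begin{proof}
Let $N$ be an integer with $Na\geq5$, let $p=\lfloor(Na-1)/2\rfloor$, and let $J=T_{p,p+1}$. The knot $J$ is nontrivial, and
\[2\br(J)=2p\geq Na-2.\]
The standard grid diagram of $J$ has $2p+1$ vertical segments. After stabilizing it once if $Na$ is even, we have a grid diagram with exactly $Na$ vertical segments. By \eqref{eq:grid}, there are Legendrian knots $\gamma_+$ and $\gamma_-$ of types $J$ and $J^*$ whose Thurston-Bennequin numbers $u_+$ and $u_-$ satisfy
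\[u_++u_-=-Na.\]

Form the Legendrian satellites
\[\mathcal L_+=\Lambda_+^{(N)}(\gamma_+)\qquad\text{and}\qquad\mathcal L_-=\Lambda_-^{(N)}(\gamma_-).\]
By \eqref{eq:sat}, the link $\mathcal L_+$ has type $S'=Q(J)$, where $Q=\tau^{u_+}\Lambda_+^{(N)}$. The mirror of $\mathcal L_-$ is the satellite of $J$ with pattern
\[\tau^{-u_-}(\Lambda_-^*)^{(N)}=\tau^{-u_--Na}\Lambda_+^{(N)}=\tau^{u_+}\Lambda_+^{(N)}=Q.\]
Hence $\mathcal L_-$ has type $(S')^*$. Theorem~\ref{thm:DP} and \eqref{eq:sat} give
\begin{align*}
\alpha(S')&\leq-tb(\mathcal L_+)-tb(\mathcal L_-)\\
&=-w^2(u_++u_-)-N\,tb(\Lambda_+)-N\,tb(\Lambda_-)\\
&=N\bigl(w^2a-tb(\Lambda_+)-tb(\Lambda_-)\bigr).
\end{align*}

On the other hand, $Q$ has wrapping number $\omega$ by Lemma~\ref{lem:cover}. Inequality \eqref{eq:bridge} and Theorem~\ref{thm:Schubert} give
\[\alpha(S')\geq2\br(S')\geq2\omega\br(J)\geq\omega(Na-2).\]
Therefore
\begin{equation}\label{eq:N}
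w^2a-tb(\Lambda_+)-tb(\Lambda_-)\geq\omega\Bigl(a-\frac2N\Bigr).
\end{equation}
The result follows by letting $N$ tend to infinity.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:arc}}

\begin{proof}[Proof of Theorem~\ref{thm:arc}]
Write $S=P(K)$, and let $w$ be the winding number of $P$. Choose Legendrian representatives $\mathcal S_+$ of $S$ and $\mathcal S_-$ of $S^*$ with maximum Thurston-Bennequin number. They lie, with patterns $P$ and $P^*$, in solid tori $V_+$ and $V_-$ whose cores are $K$ and $K^*$. After a small perturbation, $\partial V_+$ and $\partial V_-$ are convex.

Neither $K$ nor $K^*$ is exceptional. Proposition~\ref{prop:embed} provides $t_\pm$-framed contact embeddings $\varphi_\pm\colon V_\pm\to J^1(S^1)$ with
\[t_+\leq\TB(K)+1\qquad\text{and}\qquad t_-\leq\TB(K^*)+1.\]
Put $a=-t_+-t_-$. Theorem~\ref{thm:DP} applied to $K$ gives
\[a\geq\alpha(K)-2\geq3.\]

Let $\Lambda_\pm=\varphi_\pm(\mathcal S_\pm)$. As smooth patterns, $\Lambda_+=\tau^{-t_+}P$ and $\Lambda_-=\tau^{-t_-}P^*$. Thus
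\[\Lambda_-^*=\tau^{t_-}P=\tau^{-a}\Lambda_+.\]
Applying Theorem~\ref{thm:DP} to $S$, and then \eqref{eq:sat} and Proposition~\ref{prop:pattern}, we obtain
\begin{align*}
\alpha(S)&=-tb(\mathcal S_+)-tb(\mathcal S_-)\\
&=w^2a-tb(\Lambda_+)-tb(\Lambda_-)\\
&\geq\omega a\geq\omega(\alpha(K)-2).\qedhere
\end{align*}
\end{proof}

\begin{remark}
The union of $\omega$ small diagonal translates of a minimal grid diagram of $K$ is a grid diagram of a satellite with wrapping number $\omega$. Hence, if $K$ is not exceptional, the least arc index of such a satellite lies between $\omega(\alpha(K)-2)$ and $\omega\,\alpha(K)$.
\end{remark}

\section{Alternating and adequate companions}\label{sec:alt}

In this section, we turn Theorem~\ref{thm:arc} into bounds on crossing number.

\begin{lemma}\label{lem:alt}
A nontrivial alternating knot is not exceptional.
\end{lemma}
\begin{proof}
Let $D$ be a reduced alternating diagram of a nontrivial, algebraically slice knot $K$. Traczyk \cite{Traczyk} proved that the signature of $K$ is $|s_AD|-c_+(D)-1$. The signature vanishes, so $|s_AD|=c_+(D)+1$. Theorem~\ref{thm:adequate} now gives
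\[\TB(K)=-c_-(D)-1.\]
If $c_-(D)=0$, then $|s_AD|=c(D)+1$. Since $|s_AD|+|s_BD|=c(D)+2$, the all-$B$ state is then a single circle, which is impossible for an adequate diagram with at least one crossing. Hence $\TB(K)\leq-2$. The same argument applies to $K^*$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:crossing}]
By Lemma~\ref{lem:alt} and Theorems~\ref{thm:arc} and~\ref{thm:adequate},
\[\alpha(S)\geq\omega(\alpha(K)-2)=\omega\,c(K).\]
Bae and Park's inequality then gives $c(S)\geq\omega\,c(K)-2$.

Suppose that $S$ is prime. If $\omega=1$, then $K$ is a connected summand of $S$, so $S=K$ and $c(S)=c(K)$. If $\omega\geq2$, then the companion torus is essential in the exterior of $S$. Menasco \cite{Menasco} proved that the exterior of a prime alternating knot contains no essential torus, so $S$ is non-alternating. Jin and Park's inequality gives $c(S)\geq\alpha(S)\geq\omega\,c(K)$.

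Finally, let $S$ be any proper satellite. If $\omega\geq2$, then
\[c(S)\geq2c(K)-2>c(K),\]
because $c(K)\geq3$. If $\omega=1$, then $S=K\#K'$ for a nontrivial knot $K'$, and Cromwell's formula gives
\[c(S)\geq\alpha(S)-2=\alpha(K)+\alpha(K')-4\geq c(K)+3.\qedhere\]
\end{proof}

\begin{remark}
The conclusion $c(S)>c(K)$ does not require covers, and so it uses Theorem~\ref{thm:Schubert} only for knots. Let $\omega\geq2$. If $c(K)\geq7$, then \eqref{eq:N} with $N=1$ gives $\alpha(S)\geq2(c(K)-2)$, and hence $c(S)\geq2c(K)-6>c(K)$. If $c(K)\leq6$, then $c(S)\geq7$, because $\br(S)\geq4$ and every knot with at most six crossings has bridge number at most three.
\end{remark}

The same argument applies to any companion whose arc index is comparable to its crossing number. For adequate knots, it gives the following result.

\begin{proposition}\label{prop:adequate}
Let $K$ be an adequate knot that is not exceptional, and let $S$ be a satellite knot with companion $K$ and wrapping number $\omega$. Then
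\[c(S)\geq\omega\bigl(c(K)-2g_T(K)\bigr)-2.\]
In particular, $c(S)>c(K)$ whenever $\omega\geq2$ and $c(K)>4g_T(K)+2$.
\end{proposition}
\begin{proof}
Theorem~\ref{thm:adequate} gives $\alpha(K)-2=c(K)-2g_T(K)$. Combine this with Theorem~\ref{thm:arc} and the inequality $c(S)\geq\alpha(S)-2$.
\end{proof}

Our method does not settle Problem 1.67 for arbitrary companions, because the arc index of a knot can be much smaller than its crossing number. We also do not know whether Theorem~\ref{thm:arc} holds for exceptional companions. The hypothesis is used only to rule out mixed tori in Proposition~\ref{prop:embed}, so any counterexample would have to involve a virtually overtwisted solid torus in $S^3$.

\end{document}
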